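\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Sm}{\mathcal S^m}
\newcommand{\Prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{Exact Glivenko--Cantelli Asymptotics for\\ Measure-Transportation-Based Directional Distribution Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hallin, Liu, and Verdebout defined the empirical distribution function of $n$ directions on the $m$-sphere by matching them optimally with a grid, and proved that its maximal error $D_n$ tends to zero. We find the exact first-order behavior of $D_n$ for every $m\ge2$, every positive H\"older density, and sufficiently regular grids. The order is $\log n/\sqrt n$ for $m=2$ and $(\log n/n)^{1/m}$ for $m\ge3$. We identify the constants, prove almost sure convergence, and show that $D_n$ exceeds $x>1$ times its typical value with probability $n^{1-x^m+o(1)}$. For uniform data on the ordinary sphere, $\sqrt nD_n/\log n\to1$. These rates fail for generic continuous densities. A polynomial bound holds for all grids and all densities bounded away from zero and infinity.

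\medskip\noindent\textbf{Keywords:} directional statistics, optimal transport, Glivenko--Cantelli theorem, random matching, Monge--Amp\`ere equation
\end{abstract}

\section{Introduction}

Observations on the unit sphere $\Sm\subset\R^{m+1}$ have no natural order, and hence no classical distribution function. Measure transportation supplies one. Following the Euclidean construction of Hallin et al.\ (2021), Hallin, Liu, and Verdebout (2022) take as distribution function of a law $\rm P$ its optimal transport $F$ to the uniform law. The empirical version $F^{(n)}$ is the optimal matching of a sample $Z_1,\dots,Z_n$ with an $n$-point grid. Their central asymptotic result is a Glivenko--Cantelli theorem: if the density of $\rm P$ is bounded away from zero and infinity and the grids are asymptotically uniform, then, with $d$ the geodesic distance,
\begin{equation}\label{Dn}
D_n:=\max_{1\le i\le n}d\big(F^{(n)}(Z_i),F(Z_i)\big)\longrightarrow0\quad\text{a.s.}
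\end{equation}
Hallin and Liu (2024) extend this to other manifolds. Euclidean results on uniform consistency are given by Ghosal and Sen (2022) and Segers (2022). The known sharp rates mostly concern integrated losses. A recent example is Gonz\'alez-Sanz, Mordant, and Sheng (2026), who treat the $L^1$ error of semidiscrete potentials.

For uniform $\rm P$, $D_n$ is the longest edge of a quadratic random matching. If the matching is instead chosen to minimize its longest edge, that edge has order $(\log n)^{3/4}/\sqrt n$ in the square (Leighton and Shor, 1989) and $(\log n/n)^{1/m}$ in the cube for $m\ge3$ (Shor and Yukich, 1991). Those results give only lower bounds for the quadratic matching. The latter has been studied through the linearization proposed by Caracciolo et al.\ (2014); see Ambrosio, Stra, and Trevisan (2019) for the cost and Ambrosio, Glaudo, and Trevisan (2019) for the map in $L^2$. Armegioiu et al.\ (2026) obtain the exact constants for all finite power costs on the two-dimensional torus, and Feng and Mordant (2026) obtain limit laws for the quadratic cost. The work closest to ours is that of Goldman, Huesmann, and Otto (2021) and Goldman and Huesmann (2022). In flat space, with one marginal equal to Lebesgue measure, they control the displacement near a given point and identify its local averages with a curl-free Gaussian free field. To our knowledge, the exact asymptotics of the \emph{maximal} displacement have not been obtained, even in that setting.

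This paper determines the exact asymptotics of \eqref{Dn}. We prove
\begin{enumerate}
\item[(i)] a polynomial bound on $D_n$ under the original assumptions;
\item[(ii)] our main result: the exact rate, constant, and tail exponent of $D_n$ in every dimension $m\ge2$, for H\"older densities and regular grids;
\item[(iii)] that H\"older continuity in (ii) cannot be replaced with continuity.
\end{enumerate}

Like Goldman, Huesmann, and Otto, we compare averaged displacements with a linear field, one scale at a time. Two further arguments are needed. First, both marginals are discrete here, so the displacement need not be close to a gradient, and errors of the size of the grid spacing could accumulate over the $\log n$ scales. We exclude this by using the invariance of the sample under volume-preserving flows. (The relation between displacements and derivatives of the cost is also used by Feng and Mordant.) Second, we pass from averages to the maximum by blowing up at the scale of $D_n$ itself. For $m=2$, this reduces the problem to the maximum of a log-correlated field. For $m\ge3$, the limit is nonlinear and the constant comes from a sharp inequality for the Monge--Amp\`ere operator.

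Section~\ref{sec2} collects the facts we need on measure transportation. Section~\ref{sec3} states the results, Section~\ref{sec4} applies them to goodness-of-fit, and Section~\ref{sec5} concludes. The proofs are in the Appendix.

\section{Measure transportation on the hypersphere}\label{sec2}

Throughout, $m\ge2$, $\sigma$ is the surface measure on $\Sm$, $\omega:=\sigma(\Sm)$, and $c:=d^2/2$. Let $\mathfrak P$ be the class of laws ${\rm P}=f\sigma$ with $f$ bounded away from zero and infinity. By McCann (2001), the optimal transport from $\rm P$ to $\sigma/\omega$ is $F(z)=\exp_z(-\nabla\psi(z))$, where $\psi$ and its $c$-transform $\psi^c$ satisfy
\[
B(z,y):=c(z,y)-\psi(z)-\psi^c(y)\ge0,\qquad B(z,F(z))=0 .
\]
Part (i) of the next statement is due to Loeper (2011). Part (ii) combines it with Liu, Trudinger, and Wang (2010); see also Figalli, Kim, and McCann (2013).

\begin{proposition}\label{reg}
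Let ${\rm P}\in\mathfrak P$.
\begin{enumerate}
\item[(i)] The functions $\psi$ and $\psi^c$ are $C^{1,\beta}$ for some $\beta=\beta(m)\in(0,1]$, and $|\nabla\psi|<\pi$. The map $F$ is a homeomorphism with inverse $Q(y)=\exp_y(-\nabla\psi^c(y))$.
\item[(ii)] If $f$ is H\"older continuous, then $\psi\in C^{2,\alpha}$ for some $\alpha\in(0,1)$.
\end{enumerate}
\end{proposition}

In case (ii), $F$ has Jacobian $\omega f$ and is a $C^{1,\alpha}$ diffeomorphism. For $u=F(z)$, put
\[
W(z):=\nabla^2_{zz}c(z,u)-\nabla^2\psi(z),\qquad N(z):=\nabla^2_{zy}c(z,u),\qquad A(u):=N(z)^\top W(z)^{-1}N(z).
\]
The matrix $N$ is invertible and $W\ge0$. Differentiating $\nabla_zc(z,F(z))=\nabla\psi(z)$ gives $W=-N\,DF$. Hence $W$ and $A$ are positive definite and $\alpha$-H\"older. Define the \emph{anisotropy} of $\rm P$ by
\[
\Theta=\Theta({\rm P}):=\max_{u\in\Sm}\left(\frac{(\det A(u))^{1/m}}{\lambda_{\min}(A(u))}\right)^{1/2}\ge1 .
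\]
For uniform $\rm P$, $A=I$ and $\Theta=1$.

We also need the J\"orgens--Calabi--Pogorelov theorem and its extension by Caffarelli and Li (2003, Theorems 1.1 and 1.2). For continuous positive right-hand sides, their viscosity solutions are the same as Alexandrov solutions.

\begin{proposition}\label{CL}
Let $\rho$ be continuous and positive on $\R^m$, with $\rho=1$ outside a compact set. Let $g:\R^m\to\R$ be a convex Alexandrov solution of $\det D^2g=\rho$. If $\rho\equiv1$, then $g$ is a quadratic polynomial. If $m\ge3$, then $g$ differs from a quadratic polynomial by $O(|x|^{2-m})$ at infinity.
\end{proposition}

\section{Rates and constants in the Glivenko--Cantelli theorem}\label{sec3}

Let $Z_1,\dots,Z_n$ be i.i.d.\ with law $\rm P$, and let $g_1,\dots,g_n\in\Sm$ be a grid, which depends on $n$. Set $F^{(n)}(Z_i):=g_{T(i)}$, where the permutation $T$ minimizes $\sum_ic(Z_i,g_{T(i)})$. Any measurable choice of minimizer may be used. Write
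\[
U_i:=F(Z_i),\qquad Y_i:=F^{(n)}(Z_i),\qquad \mu_n:=\frac\omega n\sum_i\delta_{U_i},\qquad\nu_n:=\frac\omega n\sum_j\delta_{g_j}.
\]
The $U_i$ are i.i.d.\ uniform, and $\mu_n$, $\nu_n$, and $\sigma$ have the same mass. Wasserstein distances are denoted by $\mathcal W_1$ and $\mathcal W_2$.

\subsection{A bound under the original assumptions}

\begin{proposition}\label{poly}
There is $\gamma=\gamma(m)>0$ such that, for every ${\rm P}\in\mathfrak P$, every sample, and every grid,
\[
D_n\le C({\rm P})\,\big(\mathcal W_1(\mu_n,\sigma)+\mathcal W_1(\nu_n,\sigma)\big)^\gamma .
\]
\end{proposition}

This inequality is deterministic and contains \eqref{Dn}. In particular, it applies to the data-driven grids of parallels and meridians of Hallin, Liu, and Verdebout.

\subsection{Exact asymptotics}

Put
\[
h=h_n:=\Big(\frac{\omega\log n}n\Big)^{1/m},\qquad a_n:=\begin{cases}\log n/\sqrt n,&m=2,\\ h_n,&m\ge3.\end{cases}
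\]
A sharp result requires a condition on the grid, since a coarse grid by itself makes $D_n$ large.

\medskip\noindent\textbf{Assumption G.} The grids are deterministic, and there is a sequence $\eps_n=o(a_n)$ such that $\mathcal W_2(\nu_n,\sigma)\le\eps_n$ and
\[
\Big|\int\zeta\dd(\nu_n-\sigma)\Big|\le\eps_n^2R^m\|\nabla^2\zeta\|_\infty
\]
for every $C^2$ function $\zeta$ supported in a cap of radius $R\ge\eps_n$.

\medskip
Such grids exist for all large $n$. Take a partition of $\Sm$ into $n$ cells of equal area and diameter $O(n^{-1/m})$ (Leopardi, 2009), and let $g_j$ be the normalized centroid of the $j$th cell. The linear Taylor term $\nabla\zeta(g_j)\cdot(y-g_j)$ integrates to zero over that cell, so Assumption G holds with $\eps_n=Cn^{-1/m}$.

For $m\ge3$, call $v\in C_c^\infty(\R^m)$ \emph{admissible} if $I+D^2v>0$ everywhere, and define
\begin{equation}\label{kappa}
\kappa_m:=\sup\Big\{\|\nabla v\|_\infty:\ v\text{ admissible},\ -\int_{\R^m}\log\det(I+D^2v)\le1\Big\}.
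\end{equation}
The integral constraint involves a nonnegative quantity, because $\int\Delta v=0$ and $\log\det(I+D^2v)\le\Delta v$. Finally, let
\[
t_n:=\Theta\,\frac{\log n}{\sqrt n}\quad(m=2),\qquad t_n:=\Theta\,\kappa_m\Big(\frac{\omega\log n}n\Big)^{1/m}\quad(m\ge3).
\]
The following is our main result.

\begin{proposition}[Exact Glivenko--Cantelli asymptotics]\label{main}
We have $0<\kappa_m<\infty$ for $m\ge3$. Let $m\ge2$, let $f$ be positive and H\"older continuous, and let Assumption G hold. Then
\begin{enumerate}
\item[(i)] $D_n/t_n\to1$ in probability, and almost surely if the samples are the initial segments of one i.i.d.\ sequence;
\item[(ii)] $\Prob(D_n>xt_n)=n^{1-x^m+o(1)}$ for every $x>1$.
\end{enumerate}
\end{proposition}

By (ii) and the Borel--Cantelli lemmas, $\limsup D_n/t_n\le2^{1/m}$ a.s.\ for an arbitrary triangular array of samples, with equality if the rows are independent. For $m=2$, the longest edge of the quadratic matching exceeds the Leighton--Shor order by a factor $(\log n)^{1/4}$. For $m\ge3$, it has the Shor--Yukich order.

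\subsection{The role of smoothness}

It is natural to ask whether the rate $a_n$ holds throughout $\mathfrak P$. It does not.

\begin{proposition}\label{generic}
Fix grids satisfying Assumption G. In the space of positive continuous densities with the uniform norm, the densities for which $D_n/a_n$ is not bounded in probability contain a dense $G_\delta$ set.
\end{proposition}

The reason is that $\Theta$ is unbounded on every open set of densities. This is a form of the failure of second-derivative estimates for Monge--Amp\`ere equations with continuous data (Wang, 1995).

\section{Directional goodness-of-fit}\label{sec4}

Let ${\rm P}_0$ have a positive H\"older density and distribution function $F_0$, and let Assumption G hold. The Kolmogorov--Smirnov statistic for the hypothesis ${\rm P}={\rm P}_0$ is $\max_id(F^{(n)}(Z_i),F_0(Z_i))$. By Proposition~\ref{main}, its critical value at any fixed level is $(1+o(1))t_n$, with $t_n$ computed from ${\rm P}_0$. The test that rejects above $xt_n$, with $x>1$, has size $n^{1-x^m+o(1)}$. By Proposition~\ref{poly}, its power tends to one against every other law in $\mathfrak P$. For testing uniformity on $\mathcal S^2$, this threshold is $x\log n/\sqrt n$.

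\section{Conclusions}\label{sec5}

For H\"older densities and regular grids, we have obtained the rate, the constant, and the tail exponent in the directional Glivenko--Cantelli theorem. Some regularity beyond continuity is necessary. We have no closed form for $\kappa_m$, we do not claim that the exponent in Proposition~\ref{poly} is optimal, and we do not obtain a limit law for $D_n-t_n$.

\appendix
\section{Proofs}

Constants $C$ may depend on $m$, on $\rm P$, and on the exponent $p$ fixed below. They do not depend on $n$, which is taken large. Euclidean balls centered at $0$ are denoted by $B_R$.

\subsection{Proof of Proposition \ref{poly}}

Put $b(u,y):=B(Q(u),y)$ and $\pi_n:=\frac\omega n\sum_i\delta_{(U_i,Y_i)}$. Subtracting $\psi$ and $\psi^c$ from the cost does not change the optimal permutations. So $\pi_n$ is optimal for $b$, and its support is $b$-cyclically monotone.

Since $\exp_z$ is $1$-Lipschitz, $c(\exp_zw,y)\le|w-\log_zy|^2/2$. Thus, for $|w|\le\pi$,
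\[
0\le B(\exp_zw,y)\le B(z,y)+\langle\log_zF(z)-\log_zy,\,w\rangle+C|w|^{1+\beta},
\]
and $|\log_zF(z)-\log_zy|\ge d(F(z),y)$. Optimizing over $w$ gives the lower bound in
\begin{equation}\label{bb}
C^{-1}d(u,y)^{1+1/\beta}\le b(u,y)\le Cd(u,y)^{1+\beta}.
\end{equation}
The upper bound is the same expansion in the second variable, taken at $(z,F(z))$.

Let $\delta:=\mathcal W_1(\mu_n,\sigma)+\mathcal W_1(\nu_n,\sigma)$, which we may assume small, and $s:=C\delta^{1/(m+1+1/\beta)}$. Testing with a tent function shows that every cap of radius $s$ has $\mu_n$-mass at least $s^m/C$. Also $\int b\dd\pi_n\le C\delta$. So every such cap contains a $U_j$ with $b(U_j,Y_j)\le C\delta s^{-m}$, and then $d(U_j,Y_j)\le Cs$ by \eqref{bb}.

Let $(x_0,y_0)$ be a matched pair at distance $D_n$. Choose $k\le C(1+D_n/s)$ of these short pairs $(x_j,y_j)$, spaced at most $Cs$ apart along the geodesic from $x_0$ to $y_0$, and put $y_{k+1}:=y_0$. Cyclical monotonicity gives
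\[
C^{-1}D_n^{1+1/\beta}\le b(x_0,y_0)\le\sum_{j=0}^kb(x_j,y_{j+1})\le C(D_n+s)s^\beta .
\]
Hence $D_n\le Cs^{\beta^2}$.\qed

\subsection{Local coordinates and a good event}

Until Section~\ref{as} inclusive, the assumptions of Proposition~\ref{main} are in force. Then \eqref{bb} holds with $\beta=1$. Near the diagonal,
\begin{equation}\label{grad}
\nabla_ub(u,y)=DQ(u)^\top\big[\nabla_zc(Q(u),y)-\nabla_zc(Q(u),u)\big]=-A(u)\log_uy+O(d(u,y)^2).
\end{equation}

\paragraph{Charts.} For $u\in\Sm$, let $\lambda_u:=(\det A(u))^{1/m}$. Choose a linear map $L_u:\R^m\to T_u\Sm$ with $L_u^\top A(u)L_u=\lambda_uI$, such that $e_1$ is a singular direction with $|L_ue_1|=\|L_u\|$. Then $|\det L_u|=1$ and $\max_u\|L_u\|=\Theta$. Composing $L_u$ with the azimuthal equal-area map at $u$ gives a chart centered at $u$ in which $\sigma$ is Lebesgue measure. These charts are uniformly smooth on $B_{4mR_0}$ for a small dyadic number $R_0$. We use the same letters for points, functions, and measures read in a chart. By \eqref{grad}, for $|x|,|y|\le R\le4mR_0$,
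\begin{equation}\label{frozen}
\nabla_xb(x,y)=\lambda_u(x-y)+O(R^\alpha|x-y|),\qquad d(x,y)=(1+O(R))\,|L_u(x-y)|.
\end{equation}

Let $n_k:=\lceil e^{\sqrt k}\rceil$. For $n_k\le n<n_{k+1}$, the \emph{centers} are the points of a fixed maximal $n_k^{-1/m}$-separated subset of $\Sm$. Their number is of order $n$.

\paragraph{Kernels.} Fix a smooth radial probability density $\eta$ supported in $B_1$, and put $\eta_R:=R^{-m}\eta(\cdot/R)$. By Newton's theorem, $\Delta\Gamma_R=\eta_{R/2}-\eta_R$ has a smooth radial solution supported in $B_R$, and $\Gamma_R=R^{2-m}\Gamma_1(\cdot/R)$. For a coordinate vector $e$,
\begin{equation}\label{helm}
(\eta_{R/2}-\eta_R)\,e=\nabla\partial_e\Gamma_R+R^{-m}w_R,\qquad w_R:=(e\Delta\Gamma_1-\nabla\partial_e\Gamma_1)(\cdot/R).
\end{equation}
The field $w_R$ is divergence-free and supported in $B_R$, with $|w_R|+R|Dw_R|\le C$. Its flow $\Phi_t$ preserves $\sigma$. In the chart of a center $u$, and for dyadic $r\le R_0$, define
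\[
\xi_u(r):=\int\eta_r(x)(y-x)\dd\pi_n,\qquad S_u(r):=\int\zeta_r\dd\mu_n,\qquad \zeta_r:=-\sum_{r<R\le R_0}\nabla\Gamma_R,
\]
where the sum is over dyadic $R$. We will compare the mean displacement $\xi_u$ with the linear statistic $S_u$.

An event has \emph{overwhelming probability} if, for each $q$, its probability is at least $1-n^{-q}$ once the constants in its definition are large enough. Since $\omega/n=h^m/\log n$, Bernstein's inequality gives, for a fixed function $g$ and with overwhelming probability,
\begin{equation}\label{bern}
\Big|\int g\dd(\mu_n-\sigma)\Big|\le C\big(h^{m/2}\|g\|_2+h^m\|g\|_\infty\big).
\end{equation}

\begin{lemma}\label{inv}
Let $G:(\Sm)^n\to\R$ be symmetric, with $|G(\mathbf u)-G(\mathbf u')|\le\frac\omega n\sum_id(u_i,u_i')$. Let $h\le R\le R_0$ and $|t|\le h$, and let $\Phi_t$ act on each coordinate of $\mathbf U=(U_1,\dots,U_n)$. With overwhelming probability, uniformly in these data,
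\[
|G(\Phi_t\mathbf U)-G(\mathbf U)|\le CR^mh(h/R)^{1/3}.
\]
\end{lemma}

\begin{proof}
Divide $[-R,R]^m$ into congruent cubes with centers $z_j$ and side $l\asymp R^{2/3}h^{1/3}$. Condition on the points outside $[-R,R]^m$ and on the cube containing each of the other points. By symmetry, the conditional mean of $G(\mathbf U)$ is a function $\bar G(\mathbf k)$ of the cube counts $\mathbf k=(k_j)$ and of the outside points.

With overwhelming probability there are at most $C(R/h)^m\log n$ inside points. They are conditionally independent, and each affects $G$ by at most $Cl\omega/n$. McDiarmid's inequality gives
\[
|G(\mathbf U)-\bar G(\mathbf k)|\le ClR^m(h/R)^{m/2}\le CR^mh(h/R)^{1/3}.
\]
The sample $\Phi_t\mathbf U$ has the same law and the same outside points. So the same bound holds for it, with its counts $\mathbf k'$.

Coupling points in different cubes by translation shows that $|\bar G(\mathbf k')-\bar G(\mathbf k)|$ is at most $C\omega/n$ times the $\mathcal W_1$ distance between $\sum k_j\delta_{z_j}$ and $\sum k'_j\delta_{z_j}$. Let $N_{ij}$, $i\ne j$, count the points moved by $\Phi_t$ from cube $i$ to cube $j$. Only $O((R/l)^m)$ pairs can occur. They satisfy $|z_i-z_j|\le Cl$ and $\E N_{ij}\le C(l/h)^{m-1}\log n$. Since $\Phi_t$ preserves volume, $\sum_j\E N_{ij}=\sum_j\E N_{ji}$. Hence, for every $1$-Lipschitz $\theta$,
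\[
\sum_j\theta(z_j)(k_j'-k_j)=\sum_{i\ne j}(N_{ij}-\E N_{ij})\big(\theta(z_j)-\theta(z_i)\big)\le Cl\sum_{i\ne j}|N_{ij}-\E N_{ij}|.
\]
By Bernstein's inequality, each term of the last sum is at most $C(l/h)^{(m-1)/2}\log n$ with overwhelming probability. Kantorovich duality then gives
\[
|\bar G(\mathbf k')-\bar G(\mathbf k)|\le CR^mh(h/l)^{(m-1)/2}\le CR^mh(h/R)^{1/3}.\qedhere
\]
\end{proof}

Define the matching cost and its Lipschitz envelope by
\[
\cC(\mathbf u):=\frac\omega n\min_T\sum_ib(u_i,g_{T(i)}),\qquad
\cC_\Lambda(\mathbf u):=\min_{\mathbf u'}\Big\{\cC(\mathbf u')+\Lambda\frac\omega n\sum_id(u_i,u_i')\Big\}\le\cC(\mathbf u).
\]
Fix $p\ge2$. Let $\Omega_n$ be the event on which the following hold for all centers, all coordinate vectors $e$, and all dyadic $R\in[h,R_0]$ and $\Lambda\in[a_n,1]$.
\begin{enumerate}
\item[(E1)] Every cap $V$ satisfies $|\mu_n(V)-\sigma(V)|\le C(h^m+\sqrt{h^m\sigma(V)})$.
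\item[(E2)] $\mathcal W_2(\mu_n,\sigma)\le C(n^{-1/m}+\sqrt{\log n/n})$, which is $o(a_n)$.
\item[(E3)] $|\int\nabla\Gamma_R\dd\mu_n|\le Ch(h/R)^{m/2-1}$. If $m=2$, also $|S_u(R)|\le Ca_n$.
\item[(E4)] The bound of Lemma~\ref{inv} holds for $G=\cC_\Lambda/\Lambda$ and $t=\pm h(h/R)^{1/6}$.
\end{enumerate}
For large enough constants, $\Prob(\Omega_n^c)\le n^{-p}$. Indeed, (E1) and (E3) follow from \eqref{bern} and a union bound, after bracketing all caps by polynomially many caps. The bound in (E2) holds for the expectation (Ajtai, Koml\'os, and Tusn\'ady, 1984; see Borda, 2023, for compact manifolds). Moreover, $\mathcal W_2(\mu_n,\sigma)$ is a $Cn^{-1/2}$-Lipschitz function on $(\Sm)^n$, so Gaussian concentration applies. Finally, (E4) follows from Lemma~\ref{inv} and a union bound.

Put $D:=\max(D_n,a_n)\ge h$. Uniformly on $\Omega_n$, Proposition~\ref{poly} gives $D\to0$. By \eqref{bb}, (E2), and Assumption G, we also have, uniformly on $\Omega_n$,
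\begin{equation}\label{L2}
\int d^2\dd\pi_n\le C\int b\dd\pi_n\le C\,\mathcal W_2^2(\mu_n,\nu_n)=o(a_n^2).
\end{equation}

\subsection{Linearization of the mean displacement}

\begin{lemma}\label{lin}
There are a constant $C_0$ and a deterministic sequence $\delta_n\to0$ such that, on $\Omega_n$, for all centers $u$ and all dyadic $r\in[C_0D,R_0]$,
\[
|\xi_u(r)-S_u(r)|\le CD\big\{(D/r)^{1/6}+\delta_n\big\}.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: $\cC_\Lambda(\mathbf U)=\cC(\mathbf U)$ for some dyadic $\Lambda\in[a_n,CD]$.}
By linear programming duality, there are numbers $q_i$ such that the minimum in $\Psi(x):=\min_i\{b(x,Y_i)-q_i\}$ is attained at the index $i$ when $x=U_i$. Thus
\[
\Psi(x)-\Psi(U_i)\le b(x,Y_i)\le C(d(x,U_i)+D)^2 .
\]
By (E1), every cap of radius $CD$ contains a sample point. Chaining the last inequality through sample points along a geodesic gives $\Psi(x)-\Psi(U_i)\le CD(d(x,U_i)+D)$ for all $x$ and $i$. If $i$ attains the minimum at $x$, then
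\[
C^{-1}d(x,Y_i)^2\le b(x,Y_i)=\Psi(x)-\Psi(U_i)+b(U_i,Y_i)\le CD(d(x,Y_i)+D),
\]
so $d(x,Y_i)\le CD$. By \eqref{grad}, $\Psi$ is therefore $CD$-Lipschitz. For every $\mathbf u'$,
\[
\cC(\mathbf u')\ge\frac\omega n\sum_i(\Psi(u_i')+q_i)\ge\cC(\mathbf U)-CD\frac\omega n\sum_id(u_i',U_i),
\]
which proves the claim.

\textbf{Step 2: the divergence-free part.}
Let $R\in[C_0D,R_0]$ be dyadic and $t=\pm h(h/R)^{1/6}$. Use (E4) and Step 1, and then use the old permutation as a competitor for $\Phi_t\mathbf U$:
\begin{align*}
-CDR^mh(h/R)^{1/3}&\le\cC_\Lambda(\Phi_t\mathbf U)-\cC_\Lambda(\mathbf U)\le\cC(\Phi_t\mathbf U)-\cC(\mathbf U)\\
&\le\int\big[b(\Phi_tx,y)-b(x,y)\big]\dd\pi_n\\
&\le\lambda_ut\int w_R(x)\cdot(x-y)\dd\pi_n+CR^m\big(t^2+|t|DR^\alpha\big).
\end{align*}
The last line integrates \eqref{frozen} along the flow and uses $\mu_n(B_R)\le CR^m$. Taking both signs of $t$ gives
\begin{equation}\label{curl}
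R^{-m}\Big|\int w_R(x)\cdot(y-x)\dd\pi_n\Big|\le CD\big\{(h/R)^{1/6}+R^\alpha\big\}.
\end{equation}

\textbf{Step 3: the gradient part.}
Since $\|D^2\partial_e\Gamma_R\|_\infty\le CR^{-m-1}$, Taylor's formula, (E1), and Assumption G give
\[
\int\nabla\partial_e\Gamma_R(x)\cdot(y-x)\dd\pi_n=\int\partial_e\Gamma_R\dd(\nu_n-\mu_n)+O(D^2/R)=-\int\partial_e\Gamma_R\dd\mu_n+O(D^2/R).
\]
Fix a dyadic $R_1\le R_0$. For $r\le R_1$, insert this and \eqref{curl} into \eqref{helm}, and sum over $r<R\le R_1$:
\[
|\xi_u(r)-S_u(r)|\le CD\big\{(D/r)^{1/6}+R_1^\alpha\big\}+|\xi_u(R_1)|+|S_u(R_1)|.
\]
At all scales between $R_1$ and $R_0$, both $\xi_u$ and $S_u$ are uniformly $o(a_n)$, by \eqref{L2} and (E3). Letting $R_1\to0$ slowly with $n$ finishes the proof.
\end{proof}

\subsection{Blow-up}

To \emph{rescale by $\ell$} at a center means to divide the chart coordinates by $\ell$ and the masses by $\ell^m$.

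\begin{lemma}\label{blow}
Consider a sequence of samples in $\Omega_n$, with $n\to\infty$, together with centers $u_n$ and scales $\ell_n\to0$ such that $D/\ell_n$ is bounded. Along a subsequence, the following hold.
\begin{enumerate}
\item[(i)] The rescaled plans $\pi_n$ converge vaguely to $(\nabla\phi,\mathrm{id})_\#\mathrm{Leb}$, where $\phi(y)=|y|^2/2+v(y)$ is convex and $v$ is Lipschitz.
\item[(ii)] Every limit $(x,y)$ of rescaled matched pairs satisfies $x\in\partial\phi(y)$. In particular, $|x-y|\le\|\nabla v\|_\infty$.
\item[(iii)] If $r/\ell_n\to M\in(0,\infty)$, then $\xi_{u_n}(r)/\ell_n\to-\int\eta_M(\nabla\phi(y))\nabla v(y)\dd y$.
\item[(iv)] The Legendre transform $\phi^*$ is an Alexandrov solution of $\det D^2\phi^*=\rho$, where $\rho:=(\nabla\phi)_\#\mathrm{Leb}$ is the limit of the rescaled $\mu_n$.
\item[(v)] If $\ell_n/h\to\infty$, then $\rho=\mathrm{Leb}$ and $\nabla v$ is constant.
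\end{enumerate}
\end{lemma}

\begin{proof}
By (E1), the rescaled plans have locally bounded mass. Their displacements are bounded. Pass to a subsequence along which the plans, their supports (in the Kuratowski sense), and $u_n$, $L_{u_n}$ converge. By Assumption G, the second marginal of the limit is Lebesgue measure.

By \eqref{frozen}, $\ell_n^{-2}b(\ell_nx,\ell_ny)-\lambda_{u_n}|x-y|^2/2\to0$ locally uniformly. So the limit of the supports is cyclically monotone for the Euclidean quadratic cost. Rockafellar's theorem gives (i) and (ii), and (iii) follows from (i). For a Borel set $E$, $|\partial\phi^*(E)|=|\{y:\nabla\phi(y)\in E\}|=\rho(E)$, which is (iv).

If $\ell_n/h\to\infty$, (E1) shows that $\rho$ agrees with Lebesgue measure on all translates and dilates of a fixed ellipsoid. Hence $\rho=\mathrm{Leb}$. By Proposition~\ref{CL}, $\phi^*$ and $\phi$ are quadratic. So $\nabla v$ is affine and bounded, hence constant.
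\end{proof}

For any such sequence, we can choose dyadic $r$ and a further subsequence so that (iii) applies with $M=2^jM_0$ for all $j\ge0$ and some $M_0\in[1,2]$. If $u_n$ is a center nearest to a $U_i$ that attains $D_n$, we call it \emph{extremal}. In case (v), with extremal centers, (ii), (iii), and \eqref{frozen} give
\begin{equation}\label{attain}
|L_{u_n}\xi_{u_n}(r)|=D_n+o(\ell_n)\qquad\text{when }r/\ell_n\to M .
\end{equation}

\subsection{Proof of Proposition \ref{main} for $m=2$}\label{two}

Let $r_n\asymp a_n$ be dyadic and constant on each block $[n_k,n_{k+1})$, and write $S_u:=S_u(r_n)$.

\textbf{Step 1: reduction to the linear field.} We claim that, uniformly on $\Omega_n$,
\begin{equation}\label{red}
D_n=\max_u|L_uS_u|+o(a_n).
\end{equation}
It suffices to prove this along a subsequence of any given sequence of samples. Blow up at extremal centers with $\ell_n=D$. Here $D/h\ge a_n/h\to\infty$, so \eqref{attain} and Lemma~\ref{lin} give, for $r\sim MD$,
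\[
D_n\le|L_{u_n}S_{u_n}(r)|+CDM^{-1/6}+o(D).
\]
For large $M$, this and (E3) imply $D\le Ca_n$. Then $r/r_n$ is bounded above and below, so $S_u(r)-S_u=O(h)=o(a_n)$ at all centers, by (E3). Letting $M\to\infty$ gives the upper bound in \eqref{red}.

Conversely, $\int\eta_r\dd\mu_n\to1$ along any sequence of centers, by Lemma~\ref{blow}(v). Thus $|L_u\xi_u(r)|\le(1+o(1))D_n$ at all centers, and Lemma~\ref{lin} gives the lower bound.

\textbf{Step 2: upper tail.} We have
\[
\zeta_{r_n}(x)=-\frac{x}{2\pi|x|^2}\int_{B_{|x|}}(\eta_{r_n}-\eta_{R_0}).
\]
This function is odd, and $|\zeta_{r_n}(x)|\le C/(r_n+|x|)$. For a unit vector $e$,
\[
\int(e\cdot\zeta_{r_n})^2=\frac1{4\pi}\log\frac1{r_n}+O(1)=\frac{1+o(1)}{8\pi}\log n .
\]
If $\int g\dd\sigma=0$ and $\|g\|_\infty=O(1/r_n)=o(\sqrt n)$, then, since $\omega=4\pi$,
\begin{equation}\label{mgf}
\log\E\exp\Big(\frac{\log n}{a_n}\int g\dd\mu_n\Big)=n\log\Big(\frac1\omega\int e^{\omega g/\sqrt n}\dd\sigma\Big)=(2\pi+o(1))\int g^2\dd\sigma .
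\end{equation}
Taking $g=2x\,e\cdot\zeta_{r_n}$ gives $\Prob(e\cdot S_u>xa_n)\le n^{-x^2+o(1)}$ for $x>0$. A union bound over the centers and a fine finite net of directions yields
\begin{equation}\label{up2}
\Prob\big(\max_u|L_uS_u|>xt_n\big)\le n^{1-x^2+o(1)}.
\end{equation}

\textbf{Step 3: lower bound.} We use the multiscale second moment method of Kistler (2015). Fix a cap $V$ on which $\|L_u\|\ge\Theta-\eps$. Put $\Xi:=\max_{u\in V}e_1\cdot S_u/a_n$, the maximum being over centers. By the choice of $L_u$,
\begin{equation}\label{Xi}
\max_u|L_uS_u|\ge(\Theta-\eps)a_n\Xi .
\end{equation}

Fix an integer $K$. Let $s_j:=R_0n^{-j/(2K)}$ for $0\le j<K$, and $s_K:=0$. For $1\le j\le K$, let $g_{u,j}$ be the restriction of $e_1\cdot\zeta_{r_n}$ to $\{s_j<|x|\le s_{j-1}\}$ in the chart of $u$, and put $X_{u,j}:=a_n^{-1}\int g_{u,j}\dd\mu_n$. For fixed $u$, the $g_{u,j}$ have mean zero and disjoint supports, and $\int g_{u,j}^2\sim\log n/(8\pi K)$.

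Let $\mathcal N$ count the centers $u\in V$ such that $X_{u,j}>x/K$ for every $j$. The law of $(X_{u,j})_j$ does not depend on $u$. By \eqref{mgf}, its limiting cumulant function at speed $\log n$ is $\sum_j\lambda_j^2/(4K)$. The G\"artner--Ellis theorem gives $\E\mathcal N=n^{1-x^2+o(1)}$.

For two centers $u,u'$, let $k\in\{0,\dots,K\}$ be the smallest index with $d(u,u')\ge C_1s_k$, where $C_1$ is a large constant. There are at most $Cn^{2-(k-1)/K}$ pairs with a given $k$. For $j>k$, the function $g_{u',j}$ has $L^1$ norm at most $Cs_k$, and $|g_{u,i}|\le C/s_k$ on its support. Hence $\int g_{u,i}g_{u',j}=O(1)$ for all $i$. Apply \eqref{mgf} to
\[
g=2x\Big(\sum_{i\le K}g_{u,i}+\sum_{j>k}g_{u',j}\Big).
\]
Chernoff's inequality shows that $u$ and $u'$ are both counted with probability at most $n^{-x^2(2-k/K)+o(1)}$. Therefore
\[
\frac{\E\mathcal N^2}{(\E\mathcal N)^2}\le\sum_{k=0}^Kn^{1/K+(k/K)(x^2-1)+o(1)}\le n^{1/K+(x^2-1)_++o(1)}.
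\]
Since $\mathcal N>0$ implies $\Xi>x$, and $K$ is arbitrary, the Cauchy--Schwarz inequality gives
\begin{equation}\label{low2}
\Prob(\Xi>x)\ge n^{-(x^2-1)_+-o(1)}.
\end{equation}
As $p$ and $\eps$ are arbitrary, \eqref{red} and \eqref{up2}--\eqref{low2} prove (ii).

Finally, $\Xi$ is the maximum of a centered empirical process. Its variances are at most $v=C/\log n$, its summands are bounded by $b_0=C/\log^2n$, and $\E\Xi\le C$ by \eqref{mgf}. Talagrand's inequality (in the two-sided form of Klein and Rio, 2005) states that
\[
\Prob(|\Xi-\E\Xi|>\eps)\le2\exp\Big(-\frac{\eps^2}{C(v+b_0\E\Xi+b_0\eps)}\Big),
\]
which is at most $2n^{-\eps^2/C}$ for $\eps\le1$. Comparing with \eqref{low2} at $x=1$ gives $\liminf\E\Xi\ge1$. Hence $\Prob(\Xi<1-2\eps)\le2n^{-\eps^2/C}$ for large $n$. Together with \eqref{red}, \eqref{up2}, and \eqref{Xi}, this proves convergence in probability.\qed

\subsection{A sharp inequality for $m\ge3$}

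For a measure $\rho$ on $\R^m$, let $H(\rho):=\int(\rho\log\rho-\rho+1)$ if $\rho$ is absolutely continuous, and $H(\rho):=\infty$ otherwise. If $v$ is admissible and $\rho=(\mathrm{id}+\nabla v)_\#\mathrm{Leb}$, a change of variables gives $H(\rho)=-\int\log\det(I+D^2v)$. Replacing $v$ with $t^2v(\cdot/t)$ multiplies $\|\nabla v\|_\infty$ by $t$ and $H$ by $t^m$. So \eqref{kappa} is the best constant in $\|\nabla v\|_\infty\le\kappa_mH(\rho)^{1/m}$ for admissible $v$. We need this inequality for blow-up limits, which are neither smooth nor compactly supported. Step 2 below localizes the transport proof of Talagrand's entropy inequality (see Cordero-Erausquin, 2002).

\begin{lemma}\label{sharp}
Let $m\ge3$ and $\kappa_m<\infty$. Let $v$ be Lipschitz, with $\phi=|y|^2/2+v$ convex, and let $\rho=(\nabla\phi)_\#\mathrm{Leb}$. Suppose that $\int\eta_M\nabla v\to0$ along a sequence $M\to\infty$. Then $\|\nabla v\|_\infty\le\kappa_mH(\rho)^{1/m}$.
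\end{lemma}

\begin{proof}
Assume $H:=H(\rho)<\infty$. Constants here may depend on $H$ and $\|\nabla v\|_\infty$. Write $T:=\nabla\phi$, and let $\nabla^2v$ be the absolutely continuous part of the measure $D^2v$. The Jacobian equation (McCann, 1997) states that $\rho(T(y))\det(I+\nabla^2v(y))=1$ a.e. Hence
\[
\cE:=\Delta v-\log\det(I+\nabla^2v)\dd y=\Delta v+\log\rho(T(y))\dd y
\]
is a nonnegative measure. By splitting according to whether $|\log\rho|\le1$, we see that $\rho-1$ and $\log\rho\circ T$ both belong to $L^2+L^1$.

\textbf{Step 1: a Poincar\'e inequality.} Let $R\ge1$, and let $O$ be a ball of radius $R$ or the annulus $O_R:=B_{3R}\setminus B_{R/2}$. If $\bar c$ is the mean of $\nabla v$ on $O$, then
\begin{equation}\label{poinc}
\int_O|\nabla v-\bar c|^2\le CR^2\cE(O).
\end{equation}
Indeed, $t-\log(1+t)\ge C^{-1}\min(t^2,|t|)$ for $t>-1$, and the singular part of $D^2v$ is positive semidefinite. So $|D^2v|\le C(g\dd y+\cE)$, where $g^2$ is the density of the absolutely continuous part of $\cE$. Let $I$ denote convolution with $|y|^{1-m}$ over $O$. The Sobolev representation formula gives $|\nabla v-\bar c|\le C(Ig+I\cE)$. Since $\nabla v$ is bounded, $|\nabla v-\bar c|^2\le C((Ig)^2+I\cE)$. Now integrate, using $\|Ig\|_{L^2(O)}\le CR\|g\|_{L^2(O)}$ and $\|I\cE\|_{L^1(O)}\le CR\,\cE(O)$.

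\textbf{Step 2: a local entropy inequality.} Let $|\bar c|\le\|\nabla v\|_\infty$. Put $\bar T:=T-\bar c$ and $\bar\rho:=\rho(\cdot+\bar c)$, so that $\bar\rho=\bar T_\#\mathrm{Leb}$ and $H(\bar\rho)=H$. For $\chi\in C_c^\infty$ and $\chi_R:=\chi(\cdot/R)$, Taylor's formula gives
\begin{equation}\label{weak}
\int\chi_R(\bar\rho-1)=\int\nabla\chi_R\cdot(\nabla v-\bar c)+O\Big(R^{-2}\int_{O'}|\nabla v-\bar c|^2\Big),
\end{equation}
where $O'$ is the $2\|\nabla v\|_\infty$-neighborhood of the support of $\nabla\chi_R$.

Take $\mathbf 1_{B_1}\le\chi\le\mathbf 1_{B_2}$ and $R$ large, and put $a:=R^{-2}\int_{O_R}|\nabla v-\bar c|^2$. Then
\begin{align*}
\int\chi_R\dd\cE&=-\int\nabla\chi_R\cdot(\nabla v-\bar c)+\int\chi_R\,\bar\rho\log\bar\rho+\int(\chi_R-\chi_R\circ\bar T)\log\rho\circ T\\
&\le\int\chi_R(\bar\rho\log\bar\rho-\bar\rho+1)+Ca+\frac CR\int_{O_R}|\nabla v-\bar c|\,|\log\rho\circ T| .
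\end{align*}
Since $\log\rho\circ T\in L^2+L^1$, we obtain
\begin{equation}\label{cacc}
e(R):=\cE(B_R)\le H+C(a+\sqrt a+1/R).
\end{equation}
In particular, $e(R)\le CR^{m-2}$ for large $R$.

\textbf{Step 3: $\cE(\R^m)\le H$.} Suppose first that $e(R)\to\infty$. Choose $R_k\ge k$ so that $e(R_k)/R_k^{m-1}$ is at least half the supremum of $e(R)/R^{m-1}$ over $R\ge k$. With $e_k:=e(R_k)$, we then have $e(tR_k)\le2t^{m-1}e_k$ for all $t\ge1$. Let $\bar c_k$ be the mean of $\nabla v$ on $B_{R_k}$, and set
\[
V_k(y):=R_k^{m/2-1}e_k^{-1/2}\big(\nabla v(R_ky)-\bar c_k\big).
\]
By \eqref{poinc}, the mean square oscillation of $V_k$ on $B_t$ is at most $Ct$ for $t\ge1$. So $V_k$ is bounded in $L^2_{\rm loc}$. Applying \eqref{poinc} on balls of radius of order $\eps R_k$ gives $\int_{B_t}|V_k-\eta_\eps*V_k|^2\le C_t\eps^2$ for large $k$. Hence a subsequence converges in $L^2_{\rm loc}$ to a curl-free field $V$.

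By \eqref{weak} and $\rho-1\in L^2+L^1$, for every $\chi\in C_c^\infty$,
\[
\Big|\int\nabla\chi\cdot V_k\Big|\le C_\chi R_k^{-m/2}e_k^{-1/2}\big(R_k^{m/2}+e_k\big)\longrightarrow0 .
\]
So $V$ is also divergence-free, hence harmonic. Its oscillation grows sublinearly, so it is constant. Its mean on $B_1$ vanishes, so $V=0$. Thus $a=o(e_k)$ in \eqref{cacc} with $R=R_k$ and $\bar c=\bar c_k$, which is a contradiction.

Therefore $\cE$ is finite and $\cE(O_R)\to0$. Take $\bar c$ to be the mean of $\nabla v$ on $O_R$. Then $a\to0$ by \eqref{poinc}, and \eqref{cacc} gives $\cE(\R^m)\le H$.

\textbf{Step 4: approximation.} Let $v_\eps:=\eta_\eps*v$. Then $I+D^2v_\eps>0$. By monotonicity and concavity of $\log\det$,
\[
\int\big[\Delta v_\eps-\log\det(I+D^2v_\eps)\big]\le H .
\]
The Hessian $D^2v_\eps$ is bounded and Lipschitz. It therefore belongs to $L^2$ and tends to zero at infinity. By Sobolev's inequality, $\nabla v_\eps$ differs from a constant vector by an element of $L^{2m/(m-2)}$. That vector is zero, by the assumption on $\int\eta_M\nabla v$. H\"older's inequality now gives $R^{-2}\int_{O_R}|\nabla v_\eps|^2\to0$.

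Let $v_{\eps,R}:=\chi_R(v_\eps-\bar v)$, with $\chi$ as in Step 2 and $\bar v$ the mean of $v_\eps$ on $O_R$. Outside $B_R$, its Hessian tends to zero in $L^\infty$ and, by Poincar\'e's inequality, in $L^2$. So $v_{\eps,R}$ is admissible for large $R$, and
\[
-\int\log\det(I+D^2v_{\eps,R})=\int\big[\Delta v_{\eps,R}-\log\det(I+D^2v_{\eps,R})\big]\le H+o(1).
\]
Since $\nabla v_{\eps,R}=\nabla v_\eps$ on $B_R$, we get $\|\nabla v_\eps\|_\infty\le\kappa_mH^{1/m}$. Let $\eps\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{main} for $m\ge3$}\label{three}

\textbf{Step 1: the order of $D_n$.} By (E3), $|S_u(r)|\le Ch(h/r)^{1/2}$. Lemma~\ref{lin} then gives, on $\Omega_n$,
\begin{equation}\label{small}
|\xi_u(r)|\le CD\big\{(D/r)^{1/6}+\delta_n\big\}.
\end{equation}
If $D_n/h\to\infty$ along a sequence of samples in $\Omega_n$, then \eqref{small} contradicts \eqref{attain} for $\ell_n=D_n$ and large $M$. Hence $D_n\le Ch$ on $\Omega_n$.

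We may therefore apply Lemma~\ref{blow} with $\ell_n=h$ at arbitrary centers. Let $\tilde\mu_{n,u}$ be $\mu_n$ rescaled by $h$ at $u$. Each of its atoms has mass $1/\log n$. In any limit, \eqref{small}, Lemma~\ref{blow}(iii), and $\int|\eta_M\circ\nabla\phi-\eta_M|\le C/M$ imply
\begin{equation}\label{norm}
\int\eta_M\nabla v\to0\quad\text{along a sequence }M\to\infty .
\end{equation}

\textbf{Step 2: lower bound.} Let $v_0\ne0$ be admissible. After a translation and a rotation, $\nabla v_0(0)=\|\nabla v_0\|_\infty e_1$. Put $\phi_0:=|y|^2/2+v_0$, $\rho_0:=(\nabla\phi_0)_\#\mathrm{Leb}$, and $s:=H(\rho_0)$. Fix a cap $V$ on which $\|L_u\|\ge\Theta-\eps$. For any sequence of samples in $\Omega_n$, we claim:
\begin{equation}\label{factL}
\tilde\mu_{n,u_n}\to\rho_0\text{ for some centers }u_n\in V\quad\Longrightarrow\quad\liminf D_n/h\ge(\Theta-\eps)\|\nabla v_0\|_\infty .
\end{equation}
Indeed, in any blow-up limit, $\det D^2\phi^*=\rho_0$. Proposition~\ref{CL} and the boundedness of $\nabla v$ give $\phi^*(x)=|x|^2/2+\tau\cdot x+\tau_0+o(1)$ at infinity. By convexity, $\nabla v\to-\tau$ at infinity, so $\tau=0$ by \eqref{norm}. The function $\phi_0^*$ solves the same equation and equals $|x|^2/2$ outside a compact set. The comparison principle on large balls gives $\phi^*=\phi_0^*+\tau_0$. So $(\nabla v_0(0),0)$ is a limit of rescaled matched pairs, and \eqref{factL} follows from \eqref{frozen}.

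For an integer $J$, tile $[-J,J]^m$ by cubes $K$ of side $1/J$. Let $E_u(J)$ be the event that each $K$ contains exactly $\lfloor\rho_0(K)\log n\rfloor$ atoms of $\tilde\mu_{n,u}$. By \eqref{factL} and a diagonal argument, there is a $J$ such that, for large $n$ and all centers $u\in V$,
\[
D_n\ge(\Theta-2\eps)\|\nabla v_0\|_\infty h\qquad\text{on }\Omega_n\cap E_u(J).
\]
Select at least $n/(C_J\log n)$ centers in $V$ whose windows $[-Jh,Jh]^m$ are disjoint on the sphere. Let $\mathcal N$ count those for which $E_u(J)$ occurs. For one or two windows, all prescribed and expected counts are $O(\log n)$. The multinomial probabilities therefore equal the corresponding products of Poisson probabilities, up to a factor $1+O(\log^2n/n)$. Stirling's formula and Jensen's inequality give $\Prob(E_u(J))\ge n^{-s-o(1)}$. Thus $\E\mathcal N\ge n^{1-s-o(1)}$, and
\begin{equation}\label{low3}
\Prob(\mathcal N>0)\ge\frac{(\E\mathcal N)^2}{\E\mathcal N^2}\ge\big(1+n^{s-1+o(1)}+C_J\log^2n/n\big)^{-1}.
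\end{equation}

If $s<1$, then $\Prob(\mathcal N=0)$ is polynomially small. Comparing with $D_n\le Ch$ bounds $\|\nabla v_0\|_\infty$ uniformly over such $v_0$, so $\kappa_m<\infty$. Clearly $\kappa_m>0$. For any $x>0$ and $s>x^m$, scaling provides $v_0$ with $H(\rho_0)=s$ and $\|\nabla v_0\|_\infty>x\kappa_m$. Taking $\eps$ small, $p$ large, and $s$ close to $x^m$ in \eqref{low3} gives
\[
\Prob(D_n>xt_n)\to1\quad(x<1),\qquad\Prob(D_n>xt_n)\ge n^{1-x^m-o(1)}\quad(x>1).
\]

\textbf{Step 3: upper bound.} Blow up at extremal centers. For any sequence of samples in $\Omega_n$, Lemma~\ref{blow}(ii), \eqref{norm}, and Lemma~\ref{sharp} give:
\begin{equation}\label{factU}
\text{all vague limits of }\tilde\mu_{n,u_n}\text{ have }H\le s\quad\Longrightarrow\quad\limsup D_n/t_n\le s^{1/m}.
\end{equation}
The entropy bound is obtained as in the functional laws of Deheuvels and Mason (1992). There are countably many $\vartheta_j\in C_c(\R^m)$ such that, for every locally finite $\rho$,
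\[
H(\rho)=\sup_j\Big\{\int\vartheta_j\dd\rho-\int(e^{\vartheta_j}-1)\Big\}.
\]
Whenever the support of $\vartheta$ fits in the rescaled chart,
\[
\E\exp\Big(\log n\int\vartheta\dd\tilde\mu_{n,u}\Big)=\Big(1+\frac{\log n}n\int(e^\vartheta-1)\Big)^n\le\exp\Big(\log n\int(e^\vartheta-1)\Big).
\]
Let $j_n\le\log n$ tend to infinity slowly. Let $\mathcal H_n(s)$ be the event that $\int\vartheta_j\dd\tilde\mu_{n,u}-\int(e^{\vartheta_j}-1)\le s$ for all $j\le j_n$ and all centers. By Markov's inequality, $\Prob(\mathcal H_n(s)^c)\le Cn^{1-s}\log n$. Along samples in $\mathcal H_n(s)$, all vague limits have $H\le s$. By \eqref{factU}, if $s<x^m$, then $D_n\le xt_n$ on $\Omega_n\cap\mathcal H_n(s)$ for all large $n$. Letting $s\uparrow x^m$ and taking $p$ large gives $\Prob(D_n>xt_n)\le n^{1-x^m+o(1)}$. This completes the proof of (ii) and of convergence in probability.\qed

\subsection{Almost sure convergence}\label{as}

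Suppose that the samples come from one i.i.d.\ sequence. Almost surely, $\Omega_n$ holds for all large $n$. Since $\sum_kn_k^{-\epsilon}<\infty$ for every $\epsilon>0$, any event of polynomially small probability occurs for only finitely many of the sizes $n_k$. For $n_k\le n<n_{k+1}$, the centers are unchanged and $n-n_k=o(n)$.

Let $m=2$. The estimates of Section~\ref{two} give $\max_u|L_uS_u|/t_n\to1$ a.s.\ along $(n_k)$. By Bernstein's inequality, with overwhelming probability, the observations with indices in $(n_k,n]$ contribute at most
\[
C\big(a_n\sqrt{(n-n_k)/n}+h^2/r_n\big)=o(a_n)
\]
to every $S_u$. So the convergence holds along all $n$, and \eqref{red} concludes.

Let $m\ge3$. The number of observations with indices in $(n_k,n]$ that fall in a given cap of radius $h$ is binomial with mean $o(\log n)$. For each $\eps>0$, it exceeds $\eps\log n$ with probability smaller than every power of $1/n$. Hence, almost surely, $\tilde\mu_{n,u}$ and $\tilde\mu_{n_k,u}$ have the same vague limits along every sequence of centers. For $s>1$, $\mathcal H_{n_k}(s)$ holds for all large $k$, so \eqref{factU} gives $\limsup D_n/t_n\le1$.

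For the lower bound, take $v_0$ with $H(\rho_0)<1$. By \eqref{low3}, for each $J$, some $E_u(J)$ with $u\in V$ occurs at every large size $n_k$. Letting $J\to\infty$ slowly produces centers along which $\tilde\mu_{n,u}\to\rho_0$. Now \eqref{factL}, applied to a countable family of $v_0$ and $\eps$, gives $\liminf D_n/t_n\ge1$.\qed

\subsection{Proof of Proposition \ref{generic}}

The positive continuous densities form a Baire space. Let $\mathcal O_k$ be the set of $f$ for which $\Prob_f(D_n>ka_n)>1-1/k$ for some $n\ge k$.

The map $f\mapsto F$ is continuous for the uniform norms. Indeed, the normalized potentials converge uniformly, and $B$ vanishes only on the graph of $F$, by \eqref{bb}. Since $F^{(n)}$ depends only on the sample and the grid, Fatou's lemma shows that $\mathcal O_k$ is open. By Proposition~\ref{main}, $\mathcal O_k$ contains every H\"older density with large enough $\Theta$. It remains to show that a positive H\"older density $f$ can be uniformly approximated by H\"older densities with arbitrarily large $\Theta$.

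Fix $z_0$ and a small $\tau>0$. Use normal coordinates at $z_0$ in which $W_0:=W(z_0)$ is diagonal, with its largest entry first. Choose $\vartheta\in C_c^\infty(\R^m)$ with $\|D^2\vartheta\|_\infty\le C_m\tau$, such that $\nabla\vartheta(0)=0$ and
\[
I+D^2\vartheta(0)=\mathrm{diag}(e^\tau,e^{-\tau},1,\dots,1).
\]
For small $s$, put $\psi_s(z):=\psi(z)-s^2\vartheta(W_0^{1/2}z/s)$ and $F_s:=\exp(-\nabla\psi_s)$. Then $F_s=F+O(s)$. On the support of the perturbation, the associated matrix is
\[
W_s=W_0^{1/2}(I+D^2\vartheta)W_0^{1/2}+o(1)\qquad(s\to0).
\]

For every $z'$, the function $c(\cdot,F_s(z'))-\psi_s$ has a critical point at $z'$. It is strictly convex on a cap around $z'$ whose radius does not depend on $s$ or $z'$. Outside that cap it exceeds its value at $z'$, by \eqref{bb}, once $s$ is small. So $z'$ is its unique minimizer. It follows that $F_s$ is injective, hence a diffeomorphism, and that it is the optimal transport for the H\"older density $f_s:=|\det DF_s|/\omega$.

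Since $|\det DF_s|=\det W_s/|\det N_s|$, we have $f_s/f=\det(I+D^2\vartheta)+o(1)=1+O(\tau)$ on the support of the perturbation, and $f_s=f$ elsewhere. At $z_0$, the values of $F$, $N$, $\det W$, and $f$ are unchanged, while the largest eigenvalue of $W$ is multiplied by $e^\tau$.

Repeat the construction any finite number of times. At each step, take $s$ so small that the current density is nearly equal to $f$ on the new support. This is possible because the two agree at $z_0$. The ratio of the final density to $f$ is then $1+O(\tau)$ everywhere, with a bound independent of the number of steps. Meanwhile $\det A(F(z_0))$ stays fixed and $\lambda_{\min}(A(F(z_0)))$ tends to zero, so $\Theta\to\infty$. Thus each $\mathcal O_k$ is dense. On $\bigcap_k\mathcal O_k$, the sequence $D_n/a_n$ is not bounded in probability.\qed

\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
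\item Ajtai, M., Koml\'os, J. and Tusn\'ady, G. (1984). On optimal matchings. \emph{Combinatorica} 4.
\item Ambrosio, L., Glaudo, F. and Trevisan, D. (2019). On the optimal map in the 2-dimensional random matching problem. \emph{Discrete Contin. Dyn. Syst.} 39.
\item Ambrosio, L., Stra, F. and Trevisan, D. (2019). A PDE approach to a 2-dimensional matching problem. \emph{Probab. Theory Related Fields} 173.
\item Armegioiu, V., Goldman, M., Grotto, F. and Trevisan, D. (2026). Exact asymptotics for the 2D Euclidean random matching problem. arXiv:2609.08717.
\item Borda, B. (2023). Empirical measures and random walks on compact spaces in the quadratic Wasserstein metric. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 59.
\item Caffarelli, L. and Li, Y.Y. (2003). An extension to a theorem of J\"orgens, Calabi, and Pogorelov. \emph{Comm. Pure Appl. Math.} 56.
\item Caracciolo, S., Lucibello, C., Parisi, G. and Sicuro, G. (2014). Scaling hypothesis for the Euclidean bipartite matching problem. \emph{Phys. Rev. E} 90.
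\item Cordero-Erausquin, D. (2002). Some applications of mass transport to Gaussian-type inequalities. \emph{Arch. Ration. Mech. Anal.} 161.
\item Deheuvels, P. and Mason, D.M. (1992). Functional laws of the iterated logarithm for the increments of empirical and quantile processes. \emph{Ann. Probab.} 20.
\item Feng, S. and Mordant, G. (2026). Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four. arXiv:2609.26597.
\item Figalli, A., Kim, Y.-H. and McCann, R.J. (2013). Regularity of optimal transport maps on multiple products of spheres. \emph{J. Eur. Math. Soc.} 15.
\item Ghosal, P. and Sen, B. (2022). Multivariate ranks and quantiles using optimal transport: consistency, rates and nonparametric testing. \emph{Ann. Statist.} 50.
\item Goldman, M. and Huesmann, M. (2022). A fluctuation result for the displacement in the optimal matching problem. \emph{Ann. Probab.} 50.
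\item Goldman, M., Huesmann, M. and Otto, F. (2021). Quantitative linearization results for the Monge--Amp\`ere equation. \emph{Comm. Pure Appl. Math.} 74.
\item Gonz\'alez-Sanz, A., Mordant, G. and Sheng, S. (2026). Empirical optimal transport potentials: fast rates and a functional central limit theorem. arXiv:2608.00649.
\item Hallin, M., del Barrio, E., Cuesta-Albertos, J. and Matr\'an, C. (2021). Distribution and quantile functions, ranks and signs in dimension $d$: a measure transportation approach. \emph{Ann. Statist.} 49.
\item Hallin, M. and Liu, H. (2024). Quantiles and quantile regression on Riemannian manifolds: a measure-transportation-based approach. arXiv:2410.15711.
\item Hallin, M., Liu, H. and Verdebout, T. (2022). Nonparametric measure-transportation-based methods for directional data. arXiv:2212.10345.
\item Kistler, N. (2015). Derrida's random energy models: from spin glasses to the extremes of correlated random fields. \emph{Lecture Notes in Math.} 2143, Springer.
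\item Klein, T. and Rio, E. (2005). Concentration around the mean for maxima of empirical processes. \emph{Ann. Probab.} 33.
\item Leighton, T. and Shor, P. (1989). Tight bounds for minimax grid matching with applications to the average case analysis of algorithms. \emph{Combinatorica} 9.
\item Leopardi, P. (2009). Diameter bounds for equal area partitions of the unit sphere. \emph{Electron. Trans. Numer. Anal.} 35.
\item Liu, J., Trudinger, N.S. and Wang, X.-J. (2010). Interior $C^{2,\alpha}$ regularity for potential functions in optimal transportation. \emph{Comm. Partial Differential Equations} 35.
\item Loeper, G. (2011). Regularity of optimal maps on the sphere: the quadratic cost and the reflector antenna. \emph{Arch. Ration. Mech. Anal.} 199.
\item McCann, R.J. (1997). A convexity principle for interacting gases. \emph{Adv. Math.} 128.
\item McCann, R.J. (2001). Polar factorization of maps on Riemannian manifolds. \emph{Geom. Funct. Anal.} 11.
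\item Segers, J. (2022). Graphical and uniform consistency of estimated optimal transport plans. arXiv:2208.02508.
\item Shor, P.W. and Yukich, J.E. (1991). Minimax grid matching and empirical measures. \emph{Ann. Probab.} 19.
\item Wang, X.-J. (1995). Some counterexamples to the regularity of Monge--Amp\`ere equations. \emph{Proc. Amer. Math. Soc.} 123.
\end{list}

\end{document}
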